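\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Co}{Corollary}[section]
\numberwithin{equation}{section}
\renewcommand{\theTh}{\Roman{section}.\arabic{Th}}
\renewcommand{\theProp}{\Roman{section}.\arabic{Prop}}
\renewcommand{\theLm}{\Roman{section}.\arabic{Lm}}
\renewcommand{\theCo}{\Roman{section}.\arabic{Co}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bp}{\vec{\Phi}}
\newcommand{\bP}{\vec{\Psi}}
\newcommand{\bh}{\vec{h}}
\newcommand{\bH}{\vec{H}}
\newcommand{\bk}{\vec{k}}
\newcommand{\bV}{\vec{V}}
\newcommand{\bz}{\vec{\zeta}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\,d\mathrm{vol}}

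\begin{document}

\title{The Willmore Problem for $S^2\times S^2$ and $\CP^2$\\ in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} {\it We prove that every immersion into $\R^m$ of a closed oriented 4-manifold with $b^+>0$ satisfies $\int|\bh_0|^4\ge8\pi^2(2\chi+3\tau)$, where $\bh_0$ is the trace-free second fundamental form. Up to M\"obius transformations, equality holds only for the Clifford embedding of $S^2\times S^2$ and the Veronese embedding of $\CP^2$. This solves the Willmore problem for both manifolds in every codimension, and proves the case $S^2\times S^2$ of the generalised Willmore conjecture of Guo, Li and Wang. The same two embeddings are shown to be the unique minimisers of a family of conformally invariant energies with sixth-order Euler--Lagrange equations.}

\section{Introduction and Main Results}

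\subsection{The Willmore problem for surfaces}

Let $\bp:\Sigma\to\R^m$ be an immersion of a closed $n$-manifold, with induced metric $g_0$, second fundamental form $\bh$, mean curvature vector $\bH=\frac1n\tr\bh$, and trace-free part $\bh_0=\bh-\bH g_0$. The energy
\begin{equation}\label{defE}
\E(\bp)\;:=\;\int_\Sigma|\bh_0|^n\dv_{g_0}
\end{equation}
does not change when the ambient metric is rescaled conformally. We may therefore regard $\bp$ as an immersion into $\R^m$ or into $S^m$, as convenient. The {\it Willmore problem} for $\Sigma$ asks for the least value of $\E$ and for the immersions which attain it.

When $n=2$, the Gauss--Bonnet theorem reduces the question to that of minimising $\int|\bH|^2$. Li and Yau \cite{LY} showed that the Veronese surface is optimal among projective planes. Marques and Neves \cite{MN} proved Willmore's conjecture that the Clifford torus is optimal among tori in $\R^3$, and indeed among all surfaces of positive genus there. The result for tori has very recently been extended to all codimensions by Ni and Wang \cite{NW}.

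\subsection{The Willmore problem in dimension four}

Much less is known when $n>2$. Pinkall \cite{Pin} used Morse theory to bound (\ref{defE}) from below by Betti numbers. O.~Kobayashi \cite{Kob2} raised the Willmore problem for $S^2\times S^2$. Guo, Li and Wang \cite{GLW} proved that the products
$$
S^p\Big(\sqrt{\tfrac{n-p}{n}}\Big)\times S^{n-p}\Big(\sqrt{\tfrac{p}{n}}\Big)\;\subset\;S^{n+1}
$$
are stable critical points of $\E$. They conjectured that each of them minimises $\E$ among hypersurfaces of the same topological type. This is known as the generalised Willmore conjecture.

From now on $n=4$, all immersions are smooth, and $\Sigma$ is closed and connected. Two minimal embeddings play a distinguished role. The first is the {\it Clifford embedding}
$$
S^2\big(1/\sqrt2\big)\times S^2\big(1/\sqrt2\big)\;\subset\;S^5\:.
$$
The second is the {\it Veronese embedding} of $\CP^2$ in the unit sphere $S^7$ of the trace-free Hermitian $3\times3$ matrices,
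$$
[z]\;\longmapsto\;\sqrt{\tfrac32}\,\Big(\frac{zz^*}{|z|^2}-\frac13\,\mathrm{Id}\Big)\:.
$$
Both induce K\"ahler--Einstein metrics with $\Ric=2g$, and both have $|\bh_0|^2=4$. Their volumes are $4\pi^2$ and $9\pi^2/2$, so their energies are $64\pi^2$ and $72\pi^2$. We say that $\bp:\Sigma\to\R^m$ is {\it standard} if it is the stereographic image of one of these two embeddings, up to a M\"obius transformation of $S^m$ and a diffeomorphism of the domain. When $\Sigma$ is oriented, it is understood that $\CP^2$ carries its complex orientation.

We write $\chi$ for the Euler characteristic of $\Sigma$ and $\tau=b^+-b^-$ for its signature.

\begin{Th}\label{main}
Let $\Sigma$ be an oriented 4-manifold with $b^+>0$. For every $m$ and every immersion $\bp:\Sigma\to\R^m$,
\begin{equation}\label{mainineq}
\int_\Sigma|\bh_0|^4\dv_{g_0}\;\ge\;8\pi^2(2\chi+3\tau)\:.
\end{equation}
Equality holds if and only if $\bp$ is standard. \hfill$\square$
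\end{Th}

\noindent
No assumption is made on the codimension or on the induced conformal class, and $\bp$ need not be an embedding.

\begin{Co}\label{cor}
The following statements hold in every codimension.
\begin{itemize}
\item[(i)] Every immersion of $S^2\times S^2$ has $\E\ge64\pi^2$, and every immersion of $\CP^2$ has $\E\ge72\pi^2$. In both cases the minimisers are exactly the standard embeddings.
\item[(ii)] If $\Sigma$ is orientable with $b_1=0$ and $b_2>0$, then
$$
\E\;\ge\;8\pi^2\big(4+2b_2+3|\tau|\big)\;\ge\;64\pi^2\:,
$$
and $\E=64\pi^2$ only for the standard embeddings of $S^2\times S^2$.
\item[(iii)] If $\Sigma$ is simply connected and admits an immersion with $\E<64\pi^2$, then $\Sigma$ is homeomorphic to $S^4$. The constant is optimal. \hfill$\square$
\end{itemize}
\end{Co}

\noindent
Item (i) contains the case $(n,p)=(4,2)$ of the conjecture of Guo, Li and Wang. Item (ii) is a four-dimensional counterpart of the theorem of Marques and Neves. The other cases of the conjecture, including $S^1\times S^3$, are not addressed here.

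The closest earlier work concerns an intrinsic problem. Kobayashi \cite{Kob1} asked whether the Einstein product metric minimises the Weyl energy on $S^2\times S^2$. Gursky \cite{Gur} proved that a closed oriented Riemannian 4-manifold with $b^+>0$ and {\it non-negative Yamabe constant} satisfies
\begin{equation}\label{gursky}
\int_\Sigma|W^+|^2\dv\;\ge\;\frac{4\pi^2}{3}(2\chi+3\tau)\:.
\end{equation}
We shall see that $|\bh_0|^4\ge6|W^+|^2$, so that (\ref{gursky}) implies (\ref{mainineq}) for such conformal classes. However, every conformal class is induced by some immersion, and for negative Yamabe constant Kobayashi's question is, as far as we know, open.

We follow Gursky in combining the Weitzenb\"ock formula, the Gauss--Bonnet formula, and a modified scalar curvature (see also \cite{GL}). The new ingredient is the choice of metric. We conformally deform $g_0$ until its scalar curvature is a constant multiple $s$ of $|\bh_0|^2$. The topology forces $s\le2$, while the Gauss equation forces $s>-1$. Only $s^2$ enters the Gauss--Bonnet formula, so this second bound removes the hypothesis on the Yamabe constant. In the equality case, the Codazzi equation yields a first integral from which the M\"obius transformation can be read off.

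\subsection{Minimisers of other conformally invariant energies}

The conclusion of Theorem~\ref{main} persists when most of the integrand is replaced by the Weyl tensor.

\begin{Th}\label{weyl}
Let $\Sigma$ and $\bp$ be as in Theorem~\ref{main}, and let $\varepsilon\ge\frac1{66}$. Then
$$
\int_\Sigma\big(|W^+|^2+\varepsilon|\bh_0|^4\big)\dv_{g_0}\;\ge\;\Big(\frac43+8\varepsilon\Big)\pi^2(2\chi+3\tau)\:,
$$
with equality if and only if $\bp$ is standard. \hfill$\square$
\end{Th}

There is also a conformally invariant energy which involves a derivative of the curvature. It was found by Guven \cite{Guv} for hypersurfaces, and by Graham and Reichert \cite{GR} and Zhang \cite{Zha} in general:
\begin{equation}\label{defG}
\G(\bp)\;:=\;\int_\Sigma\big(|\nabla^\perp\bH|^2-|\bH\cdot\bh_0|^2+3|\bH|^4\big)\dv_{g_0}\:.
\end{equation}
On the product $S^2(1)\times S^2(t)\subset\R^6$ one has
$$
\G\;=\;\pi^2\big(14-t^2-t^{-2}\big)\qquad\text{and}\qquad\E\;=\;16\pi^2\big(t+t^{-1}\big)^2\:.
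$$
Thus $\G$ is unbounded from below, as observed in \cite{GR}, and so is $\G+\beta\E$ for $\beta<\frac1{16}$. For sufficiently large $\beta$ we can identify the absolute minimisers.

\begin{Th}\label{sixth}
Let $\Sigma$ and $\bp$ be as in Theorem~\ref{main}, and let $\beta\ge\frac9{16}$. Then
$$
\G(\bp)+\beta\,\E(\bp)\;\ge\;\Big(\frac32+8\beta\Big)\pi^2(2\chi+3\tau)\:,
$$
with equality if and only if $\bp$ is standard. \hfill$\square$
\end{Th}

\noindent
We do not claim that the thresholds $\frac1{66}$ and $\frac9{16}$ are optimal.

\section{Proofs of the Theorems}

We work with metrics $g=v^{-2}g_0$, where $v$ is a smooth positive function. To such a metric we attach
\begin{equation}\label{defk}
\bk\;:=\;v^{-1}\bh_0\:,\qquad S\;:=\;|\bk|_g^2\;=\;v^2|\bh_0|^2_{g_0}\:,\qquad Z_{ij}\;:=\;g^{pq}\,\bk_{ip}\cdot\bk_{jq}-\frac S4\,g_{ij}\:.
\end{equation}
For every choice of $v$ we have $\E=\int_\Sigma S^2\dv_g$.

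Two classical formulas on a closed oriented 4-manifold will be needed (see \cite{Bes,GL}; our conventions are listed in Section~\ref{nota}). The first combines the Gauss--Bonnet and signature theorems:
\begin{equation}\label{GB}
8\pi^2(2\chi+3\tau)\;=\;\int_\Sigma\Big(4|W^+|^2+\frac{R^2}{12}-|\Ric^\circ|^2\Big)\dv_g\:.
\end{equation}
The second is the integrated Weitzenb\"ock formula for a harmonic self-dual 2-form $\omega$:
\begin{equation}\label{weitz}
0\;=\;\int_\Sigma\Big(|\nabla^g\omega|^2+\frac R3|\omega|^2-2\langle W^+\omega,\omega\rangle\Big)\dv_g\:.
\end{equation}

\subsection{The Weyl tensor of an immersion}

Fix a point of $\Sigma$ and a metric $g=v^{-2}g_0$. We identify 2-forms with skew-symmetric endomorphisms, with the inner product $-\frac14\tr(\xi\eta)$. The spaces $\Lambda^+$ and $\Lambda^-$ have orthonormal bases $(I_a)$ and $(J_b)$, $1\le a,b\le3$, each satisfying the quaternion relations, and $I_aJ_b=J_bI_a$. The nine products $\frac12I_aJ_b$ form an orthonormal basis of the trace-free symmetric endomorphisms, for the usual tensor norm. Hence
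\begin{equation}\label{expand}
\bk\;=\;\frac12\sum_{a,b}\vec m_{ab}\,I_aJ_b
\end{equation}
for some normal vectors $\vec m_{ab}$. The matrix
$$
\rho_{aa'}\;:=\;\sum_b\vec m_{ab}\cdot\vec m_{a'b}
$$
defines a positive semi-definite endomorphism $\rho$ of $\Lambda^+$, independent of the bases, with $\tr\rho=S$. Denoting its eigenvalues by $\rho_1,\rho_2,\rho_3$, we set
$$
\sigma\;:=\;\rho_1\rho_2+\rho_2\rho_3+\rho_3\rho_1\;\ge\;0\:.
$$

\begin{Lm}\label{algebra}
In any codimension,
\begin{equation}\label{Wrho}
W^+\;=\;\frac12\Big(\rho-\frac S3\,\mathrm{Id}\Big)\:,\qquad|W^+|^2\;=\;\frac{S^2}{6}-\frac\sigma2\:,\qquad|Z|^2\;\le\;\sigma\:.
\end{equation}
\end{Lm}
{\bf Proof.} The two sides of each relation scale in the same way with $v$, so we may take $g=g_0$. We choose $(I_a)$ so that $\rho$ is diagonal. Let $K_\alpha$, $H_\alpha$ and $m^\alpha_{ab}$ be the components of $\bk$, $\bH$ and $\vec m_{ab}$ in an orthonormal normal frame. By the Gauss equation, the curvature operator is
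$$
\xi\;\longmapsto\;\sum_\alpha(K_\alpha+H_\alpha)\,\xi\,(K_\alpha+H_\alpha)\;=\;\sum_\alpha K_\alpha\xi K_\alpha+\sum_\alpha H_\alpha(K_\alpha\xi+\xi K_\alpha)+|\bH|^2\xi\:.
$$
The middle term sends $\Lambda^+$ into $\Lambda^-$, because $I_aI_c+I_cI_a=-2\delta_{ac}$. The last term is a multiple of the identity. Neither contributes to $W^+$. For the first term,
$$
\sum_\alpha K_\alpha I_cK_\alpha\;=\;\frac14\sum(\vec m_{ab}\cdot\vec m_{a'b'})\,I_aI_cI_{a'}J_bJ_{b'}\:.
$$
The summands with $b\ne b'$ are orthogonal to $\Lambda^+$. The others add up to
$$
-\frac14\sum_a\rho_a\,I_aI_cI_a\;=\;\frac14(2\rho_c-S)\,I_c\:.
$$
Removing the trace gives the first identity. The second follows, since $\sum\rho_a^2=S^2-2\sigma$.

Next we square (\ref{expand}). The terms with $a=a'$, $b\ne b'$ cancel in pairs, and so do those with $a\ne a'$, $b=b'$. Writing $m_a^\alpha:=(m^\alpha_{ab})_b\in\R^3$, we are left with
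$$
Z\;=\;\frac12\sum_{c,d}(z_c)_d\,I_cJ_d\:,\qquad\text{where}\quad z_c\;=\;\sum_\alpha m_a^\alpha\times m_{a'}^\alpha
$$
and $(c,a,a')$ is a cyclic permutation of $(1,2,3)$. The Cauchy--Schwarz inequality gives $|z_c|^2\le\rho_a\rho_{a'}$, whence $|Z|^2=\sum_c|z_c|^2\le\sigma$. \hfill$\blacksquare$

\subsection{A distinguished metric: proof of the inequality in Theorem~\ref{main}}

\begin{Prop}\label{gauge}
Suppose $b^+>0$. There are a smooth metric $g=v^{-2}g_0$ and a constant $s$ such that
$$
R_g\;=\;s\,S\qquad\text{and}\qquad-1\;<\;s\;\le\;2\:.
$$
If $s=2$, then $g$ is K\"ahler for a complex structure $I$ inducing the given orientation, and $\bk(I\cdot,I\cdot)=\bk$.
\end{Prop}
{\bf Proof.} A closed submanifold of $\R^m$ is not minimal, so $\bH\not\equiv\vec0$. Also $\bh_0\not\equiv\vec0$, for otherwise $\Sigma$ would be a round sphere and $b^+$ would vanish. As $\Sigma$ is connected, the quadratic form
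$$
Q(u)\;:=\;\int_\Sigma\big(6|\nabla u|^2+12|\bH|^2u^2\big)\dv_{g_0}
$$
is equivalent to the squared $W^{1,2}$-norm. By Rellich's theorem, $Q$ attains a minimum $\mu>0$ on the set where $\int|\bh_0|^2u^2\dv_{g_0}=1$. The minimiser may be taken non-negative, and it solves
$$
-6\Delta u+12|\bH|^2u\;=\;\mu\,|\bh_0|^2u\:.
$$
It is smooth and positive, by elliptic regularity and the strong maximum principle. The Gauss equation gives $R_{g_0}=12|\bH|^2-|\bh_0|^2$. Therefore $g:=u^2g_0$ has scalar curvature
$$
R_g\;=\;u^{-3}\big(-6\Delta u+R_{g_0}u\big)\;=\;(\mu-1)\,u^{-2}|\bh_0|^2\;=\;(\mu-1)\,S\:.
$$
We take $v:=1/u$ and $s:=\mu-1>-1$.

Since $b^+>0$, there is a non-zero harmonic self-dual 2-form $\omega$. Inserting (\ref{Wrho}) into (\ref{weitz}), we find
$$
0\;=\;\int_\Sigma\Big(|\nabla^g\omega|^2+\frac{s-2}{3}\,S|\omega|^2+\big(S|\omega|^2-\langle\rho\,\omega,\omega\rangle\big)\Big)\dv_g\:.
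$$
The last bracket is non-negative, because $\rho\ge0$ and $\tr\rho=S$. If $s\ge2$, all three terms must therefore vanish identically. Then $\omega$ is parallel, and so it has no zeros. Since $S\not\equiv0$, we obtain $s=2$. This proves that $s\le2$.

When $s=2$, a constant multiple of $\omega$ is a parallel complex structure $I\in\Lambda^+$. Choose $I_1=I$ in (\ref{expand}). The vanishing of the last bracket means that $\rho_{11}=S$, so $\vec m_{2b}=\vec m_{3b}=\vec0$ for all $b$. Hence $\bk$ commutes with $I$. \hfill$\blacksquare$\\

For the rest of this section, $g$ and $s$ are as in Proposition~\ref{gauge}, and
$$
\D\;:=\;\int_\Sigma\big(|\Ric^\circ|^2+2\sigma\big)\dv_g\;\ge\;0\:.
$$
Substituting $R=sS$ and (\ref{Wrho}) into (\ref{GB}) gives $8\pi^2(2\chi+3\tau)=\big(\frac23+\frac{s^2}{12}\big)\E-\D$. In other words,
\begin{equation}\label{deficit}
\E-8\pi^2(2\chi+3\tau)\;=\;\frac{4-s^2}{12}\,\E+\D\:.
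\end{equation}
Since $-1<s\le2$, the right-hand side is non-negative. This proves (\ref{mainineq}).

\subsection{The equality case: proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{equality}

The number $2\chi+3\tau$ equals $8$ for $S^2\times S^2$ and $9$ for $\CP^2$, so standard embeddings give equality in (\ref{mainineq}).

Conversely, suppose that equality holds. As $\E>0$, identity (\ref{deficit}) yields $s=2$ and $\D=0$. Thus $g$ is K\"ahler--Einstein, and $Z=0$ by Lemma~\ref{algebra}. The function $S=R/2$ is then a positive constant. Multiplying $v$ by a constant, we arrange that
\begin{equation}\label{normal}
S\;=\;4\:,\qquad\Ric\;=\;2g\:,\qquad Z\;=\;0\:.
\end{equation}

\medskip\noindent
{\it Step 1: the tensor $\bk$ is parallel.} By Lemma~\ref{change} in the Appendix, the Codazzi equation reads
\begin{equation}\label{cod}
\nabla^g_l\bk_{ij}-\nabla^g_j\bk_{il}\;=\;g_{il}\,\bz_j-g_{ij}\,\bz_l\:,\qquad\text{where}\quad\bz\;:=\;v\nabla^\perp\bH-\bh_0(\nabla v,\cdot)\:.
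\end{equation}
We decompose this equation into types, in the manner of Ferus \cite{Fer}. Let $e_1,e_2$ be a unitary frame of vectors of type $(1,0)$. Since $\bk$ is $I$-invariant and $I$ is parallel, both $\bk$ and its covariant derivatives vanish on pairs of $(1,0)$-vectors. Evaluating (\ref{cod}) with $(i,j,l)=(e_p,e_q,\bar e_r)$ gives
$$
-(\nabla^g_{e_q}\bk)(e_p,\bar e_r)\;=\;\delta_{pr}\,\bz(e_q)\:.
$$
Summing over $p=r$ and using that $\bk$ is trace-free, we obtain $\bz(e_q)=\vec0$. Since $\bz$ and $\bk$ are real, it follows that
\begin{equation}\label{parallel}
\bz\;=\;\vec0\qquad\text{and}\qquad\nabla^g\bk\;=\;\vec0\:.
\end{equation}

\medskip\noindent
{\it Step 2: a first integral.} Let $P$ be the tensor defined in (\ref{defP}). By (\ref{normal}) we have $P=\frac12g$, which by Lemma~\ref{change} means that
\begin{equation}\label{hess}
\nabla^2v+v\,\bH\cdot\bh\;=\;a\,g_0\:,\qquad\text{where}\quad a\;:=\;\frac{1+|\nabla v|^2+v^2|\bH|^2}{2v}\;>\;0\:.
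\end{equation}
Consider the $\R^m$-valued function
$$
\bV\;:=\;d\bp(\nabla v)-v\bH\:.
$$
The tangential part of $d\bV$ is given by the left-hand side of (\ref{hess}). Its normal part is $\bh_0(\nabla v,\cdot)-v\nabla^\perp\bH=-\bz=\vec0$. Hence $d\bV=a\,d\bp$. Differentiating once more gives $da\wedge d\bp=\vec0$, so $a$ is constant. Thus $\bV$ is the image of $\bp$ under a dilation and a translation. The definition of $a$ now reads $v=(1+|\bV|^2)/(2a)$, so that
$$
g\;=\;\frac{4\,|d\bV|^2}{(1+|\bV|^2)^2}\:.
$$
Consequently, the inverse stereographic image $\bP:\Sigma\to S^m$ of $\bV$ is an isometric immersion of $(\Sigma,g)$. Its trace-free second fundamental form has squared norm $S=4$. If $\bH_{\bP}$ denotes its mean curvature in $S^m$, the Gauss equation gives $8=R=12(1+|\bH_{\bP}|^2)-4$. Therefore $\bP$ is minimal, that is,
\begin{equation}\label{eigen}
\Delta_g\bP\;=\;-4\bP\:.
\end{equation}

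\medskip\noindent
{\it Step 3: identification of $\bP$.} Lemma~\ref{algebra}, applied with both orientations, shows together with (\ref{parallel}) that the Weyl tensor of $g$ is parallel. Hence $g$ is locally symmetric. A compact K\"ahler manifold with positive Ricci curvature is simply connected \cite{KoS}. It follows that $(\Sigma,g)$ is a Hermitian symmetric space of compact type and complex dimension two, with $\Ric=2g$. It is thus $S^2\times S^2$ or $\CP^2$, with the metric induced by the Clifford or Veronese embedding. We call that embedding $\bP_0$.

In both cases, the eigenspace of $-\Delta_g$ for the eigenvalue $4$ is spanned by the coordinates of $\bP_0$ \cite{BGM}. By (\ref{eigen}), $\bP=L\bP_0$ for some linear map $L$. The quadratic form $B(X):=|LX|^2-|X|^2$ vanishes on the image of $\bP_0$, and it remains to show that $B=0$.

For the Clifford embedding, write $X=(x,y)\in\R^3\times\R^3$. Replacing $y$ by $-y$ shows that $B$ has no mixed term. It follows that $B=c\,(|x|^2-|y|^2)$ for a constant $c$. Since $\bP$ and $\bP_0$ induce the same metric, $c=0$.

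For the Veronese embedding, compose $B$ with the projection onto trace-free matrices and complexify. This gives a quadratic form $\tilde B$ on complex $3\times3$ matrices with $\tilde B(zz^*)=0$ for all $z\in\mathbb C^3$. Treating $z$ and $\bar z$ as independent variables, we see that $\tilde B$ vanishes on all matrices of rank one. It is therefore a linear combination of $2\times2$ minors, say $\tilde B(X)=\tr(C\operatorname{adj}X)$. By construction, $\tilde B(X+t\,\mathrm{Id})$ does not depend on $t$, whereas
$$
\operatorname{adj}(X+t\,\mathrm{Id})\;=\;\operatorname{adj}X+t\big((\tr X)\,\mathrm{Id}-X\big)+t^2\,\mathrm{Id}\:.
$$
Hence $\tr C=0$ and $\tr(CX)=0$ for all $X$, so that $C=0$.

In both cases $L$ is a linear isometry, and $\bp$ is standard. This completes the proof of Theorem~\ref{main}. \hfill$\blacksquare$\\

Item (i) of Corollary~\ref{cor} is a special case of the theorem. For item (ii), orient $\Sigma$ so that $\tau\ge0$. Then $b^+>0$ and $2\chi+3\tau=4+2b_2+3|\tau|$. This number equals $9$ if $b_2=1$, and is at least $8$ if $b_2\ge2$. If $\E=64\pi^2$, then equality holds in (\ref{mainineq}) and $\Sigma$ is not $\CP^2$, which proves (ii). In item (iii), we deduce from (ii) that $b_2=0$. Hence $\Sigma$ is a homotopy sphere, and Freedman's theorem \cite{Fre} applies. The Clifford embedding shows that the constant cannot be increased. \hfill$\blacksquare$

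\subsection{Other energies: proofs of Theorems~\ref{weyl} and~\ref{sixth}}

Put $c:=2\chi+3\tau$ and $\mathcal W:=\int_\Sigma|W^+|^2\dv_g$. We begin with Theorem~\ref{weyl}.

If $s>0$, then $R=sS$ is non-negative and not identically zero, so the Yamabe constant is positive. Gursky's inequality (\ref{gursky}) gives $\mathcal W\ge\frac43\pi^2c$. Adding $\varepsilon$ times (\ref{mainineq}) yields the desired bound, and equality in it forces equality in (\ref{mainineq}).

If $s\le0$, then $s^2<1$, and (\ref{GB}) gives $8\pi^2c<4\mathcal W+\frac1{12}\E$. Multiplying by $\frac2{11}=\frac16+\frac1{66}$, we obtain
$$
\Big(\frac43+\frac8{66}\Big)\pi^2c\;<\;\frac8{11}\,\mathcal W+\frac{\E}{66}\;\le\;\mathcal W+\frac{\E}{66}\:.
$$
Adding $\varepsilon-\frac1{66}$ times (\ref{mainineq}) yields the bound, with strict inequality.

Finally, standard embeddings have $\sigma=0$ by (\ref{deficit}). For them $\mathcal W=\E/6=\frac43\pi^2c$, and equality holds. This proves Theorem~\ref{weyl}. \hfill$\blacksquare$\\

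For Theorem~\ref{sixth}, we evaluate $\G$ in the metric $g$. Lemma~\ref{Ggauge} in the Appendix states that
\begin{equation}\label{Gg}
\G\;=\;\int_\Sigma\Big(|\bz|^2+\frac{(R+S)^2}{48}-\frac14\,|\Ric^\circ+Z|^2\Big)\dv_g\:.
\end{equation}
By Young's inequality and Lemma~\ref{algebra},
$$
|\Ric^\circ+Z|^2\;\le\;\frac32\,|\Ric^\circ|^2+3|Z|^2\;\le\;\frac32\big(|\Ric^\circ|^2+2\sigma\big)\:.
$$
Therefore $\G\ge\frac{(1+s)^2}{48}\,\E-\frac38\,\D$. Let $\gamma:=\beta+\frac3{16}\ge\frac34$. Using (\ref{deficit}), whose right-hand side is non-negative, we find
\begin{align*}
\G+\beta\E-8\pi^2\gamma c\;&=\;\G-\frac3{16}\,\E+\gamma\,(\E-8\pi^2c)\\
&\ge\;\frac{(1+s)^2-9}{48}\,\E-\frac38\,\D+\frac34\Big(\frac{4-s^2}{12}\,\E+\D\Big)\\
&=\;\frac{(2-s)(1+s)}{24}\,\E+\frac38\,\D\;\;\ge\;\;0\:.
\end{align*}
This is the announced inequality, since $8\gamma=\frac32+8\beta$.

As $s>-1$, equality forces $s=2$ and $\D=0$. Then $\bp$ is standard, by (\ref{deficit}) and Theorem~\ref{main}. Conversely, a standard embedding satisfies (\ref{normal}) and (\ref{parallel}). For it, (\ref{Gg}) gives $\G=\frac3{16}\E=\frac32\pi^2c$, and equality holds. \hfill$\blacksquare$

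\appendix
\renewcommand{\theLm}{A.\arabic{Lm}}
\section{Appendix}

\subsection{Notational Conventions}\label{nota}

Arrows mark $\R^m$-valued quantities, and a dot denotes their scalar product. The symbols $\nabla$ and $\Delta=\tr\nabla^2$ refer to $g_0$, while $\nabla^g$ and $\Delta_g$ refer to $g$. On normal-valued tensors, both connections are coupled to the same normal connection $\nabla^\perp$.

Symmetric tensors carry the usual tensor norm. We write $R$ for the scalar curvature and $\Ric^\circ$ for the trace-free Ricci tensor. The curvature operator is normalised to be the identity on the unit sphere. The tensor $W^+$ is the trace-free part of its $\Lambda^+$-block, and $|W^+|^2$ is the sum of the squares of the three eigenvalues of $W^+$. On a K\"ahler surface, for instance, $|W^+|^2=R^2/24$.

\subsection{Conformal Changes of Metric}

The formulas below are of a standard kind, and we prove them for completeness. Given $g=v^{-2}g_0$, let $\bk$, $S$ and $Z$ be as in (\ref{defk}), and define
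\begin{equation}\label{defP}
P\;:=\;\frac12\big(\Ric_g^\circ+Z\big)+\frac{R_g+S}{24}\,g\:.
\end{equation}

\begin{Lm}\label{change}
The Codazzi equation takes the form (\ref{cod}), and
$$
P\;=\;\bH\cdot\bh_0+\frac12|\bH|^2g_0+\frac{\nabla^2v}{v}-\frac{|\nabla v|^2}{2v^2}\,g_0\:.
$$
\end{Lm}
{\bf Proof.} Write $v=e^{-\varphi}$ and $\bk^0:=\bh_0$. For the metric $g_0$, the Codazzi equation is
\begin{equation}\label{cod0}
\nabla_l\bk^0_{ij}-\nabla_j\bk^0_{il}\;=\;(g_0)_{il}\nabla^\perp_j\bH-(g_0)_{ij}\nabla^\perp_l\bH\:.
\end{equation}
Since $\nabla^g_XY=\nabla_XY+d\varphi(X)Y+d\varphi(Y)X-g_0(X,Y)\nabla\varphi$, we have
$$
e^{-\varphi}\nabla^g_l\bk_{ij}\;=\;\nabla_l\bk^0_{ij}-\big(\varphi_l\bk^0_{ij}+\varphi_i\bk^0_{lj}+\varphi_j\bk^0_{il}\big)+(g_0)_{li}\,\bk^0_{jp}\varphi^p+(g_0)_{lj}\,\bk^0_{ip}\varphi^p\:.
$$
Antisymmetrising in $l$ and $j$ gives (\ref{cod}), with $\bz=e^{-\varphi}\big(\nabla^\perp\bH+\bh_0(\nabla\varphi,\cdot)\big)$.

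By the Gauss equation,
\begin{equation}\label{ricci}
\Ric_{g_0}(X,X)\;=\;3|\bH|^2|X|^2+2\,\bH\cdot\bh_0(X,X)-|\bh_0(X,\cdot)|^2\:.
\end{equation}
For $v=1$, this shows that $P$ equals $P_0:=\bH\cdot\bh_0+\frac12|\bH|^2g_0$. In general, $P$ is the sum of the Schouten tensor $\frac12\Ric^\circ+\frac{R}{24}g$ and of the covariant tensor $\frac12Z+\frac S{24}g$, which does not depend on $v$. The formula for $P$ thus follows from the transformation law of the Schouten tensor. \hfill$\blacksquare$

\begin{Lm}\label{Ggauge}
Identity (\ref{Gg}) holds for every metric $g=v^{-2}g_0$.
\end{Lm}
{\bf Proof.} For a symmetric 2-tensor $A$, let $q(A):=(\tr A)^2-|A|^2$, computed with $g_0$. By (\ref{defP}), the integrand in (\ref{Gg}) equals $|\bz|_g^2+(\tr_gP)^2-|P|_g^2$. By Lemma~\ref{change}, the right-hand side of (\ref{Gg}) is therefore
\begin{equation}\label{Gphi}
\int_\Sigma\Big(\big|\nabla^\perp\bH+\bh_0(\nabla\varphi,\cdot)\big|^2+q(P_0+A)\Big)\dv_{g_0}\:,\qquad A:=-\nabla^2\varphi+d\varphi\otimes d\varphi-\frac12|\nabla\varphi|^2g_0\:.
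\end{equation}
Since $q(P_0)=3|\bH|^4-|\bH\cdot\bh_0|^2$, this agrees with (\ref{defG}) when $\varphi=0$. We check that it does not depend on $\varphi$.

We have $q(P_0+A)=q(P_0)+2\langle T,A\rangle+q(A)$, where
$$
T\;:=\;(\tr P_0)\,g_0-P_0\;=\;\frac32|\bH|^2g_0-\bH\cdot\bh_0\:.
$$
The trace of (\ref{cod0}) is $\operatorname{div}\bh_0=3\nabla^\perp\bH$, which gives $\nabla^iT_{ij}=-(\bh_0)^i_j\cdot\nabla_i^\perp\bH$. Integrating by parts with respect to $d\mathrm{vol}_{g_0}$,
\begin{equation}\label{A1}
\int_\Sigma2\langle T,A\rangle\;=\;-\int_\Sigma\Big(2\big\langle\nabla^\perp\bH,\bh_0(\nabla\varphi,\cdot)\big\rangle+2\,\bH\cdot\bh_0(\nabla\varphi,\nabla\varphi)+3|\bH|^2|\nabla\varphi|^2\Big)\:.
\end{equation}
Moreover, $q(A)=(\Delta\varphi)^2-|\nabla^2\varphi|^2+\operatorname{div}\big(|\nabla\varphi|^2\nabla\varphi\big)$. Bochner's formula and (\ref{ricci}) then give
\begin{equation}\label{A2}
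\int_\Sigma q(A)\;=\;\int_\Sigma\Big(3|\bH|^2|\nabla\varphi|^2+2\,\bH\cdot\bh_0(\nabla\varphi,\nabla\varphi)-|\bh_0(\nabla\varphi,\cdot)|^2\Big)\:.
\end{equation}
The sum of (\ref{A1}) and (\ref{A2}) cancels the terms containing $\varphi$ in the expansion of the square in (\ref{Gphi}). \hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem{BGM} M. Berger, P. Gauduchon and E. Mazet, {\it Le spectre d'une vari\'et\'e riemannienne}, Lecture Notes in Math. 194, Springer, 1971.

\bibitem{Bes} A. L. Besse, {\it Einstein Manifolds}, Springer, 1987.

\bibitem{Fer} D. Ferus, Symmetric submanifolds of Euclidean space, {\it Math. Ann.} 247 (1980), 81--93.

\bibitem{Fre} M. H. Freedman, The topology of four-dimensional manifolds, {\it J. Differential Geom.} 17 (1982), 357--453.

\bibitem{GR} C. R. Graham and N. Reichert, Higher-dimensional Willmore energies via minimal submanifold asymptotics, {\it Asian J. Math.} 24 (2020), 571--610.

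\bibitem{GLW} Z. Guo, H. Li and C. P. Wang, The second variational formula for Willmore submanifolds in $S^n$, {\it Results Math.} 40 (2001), 205--225.

\bibitem{Gur} M. J. Gursky, The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics, {\it Ann. of Math.} 148 (1998), 315--337.

\bibitem{GL} M. J. Gursky and C. LeBrun, On Einstein manifolds of non-negative sectional curvature, {\it Ann. Global Anal. Geom.} 17 (1999), 315--328.

\bibitem{Guv} J. Guven, Conformally invariant bending energy for hypersurfaces, {\it J. Phys. A} 38 (2005), 7943--7955.

\bibitem{Kob1} O. Kobayashi, On a conformally invariant functional of the space of Riemannian metrics, {\it J. Math. Soc. Japan} 37 (1985), 373--389.

\bibitem{Kob2} O. Kobayashi, A Willmore type problem for $S^2\times S^2$, in {\it Differential Geometry and Differential Equations}, Lecture Notes in Math. 1255, Springer, 1987, 67--72.

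\bibitem{KoS} S. Kobayashi, On compact K\"ahler manifolds with positive definite Ricci tensor, {\it Ann. of Math.} 74 (1961), 570--574.

\bibitem{LY} P. Li and S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, {\it Invent. Math.} 69 (1982), 269--291.

\bibitem{MN} F. C. Marques and A. Neves, Min-max theory and the Willmore conjecture, {\it Ann. of Math.} 179 (2014), 683--782.

\bibitem{NW} R. Ni and P. Wang, The Willmore conjecture for 2-tori in the $n$-sphere, arXiv:2612.14351.

\bibitem{Pin} U. Pinkall, Inequalities of Willmore type for submanifolds, {\it Math. Z.} 193 (1986), 241--246.

\bibitem{Zha} Y. Zhang, Graham--Witten's conformal invariant for closed four dimensional submanifolds, {\it J. Math. Study} 54 (2021), 200--226.

\end{thebibliography}

\end{document}
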